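# Minimal hypersurfaces near quadratic cones and their cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Edelen and Spolaor described the stationary varifolds close to an area-minimizing quadratic cone. For varifolds without triple junctions, we prove their theorem for every quadratic cone, stable or not. We then treat the product of any quadratic cone with a line. The whole singular set of a nearby varifold lies on one $C^{1,\alpha}$ curve, and every singular point has a unique tangent cone, which is $O(p+1)\times O(q+1)$-invariant. Entire varifolds asymptotic to such a cylinder have the same symmetry. The main tool is a maximum principle on the cut locus, which replaces the Hardt–Simon barriers.

## 1. Results

Fix $p,q\ge1$ and $k\ge0$, and put $n=p+q+k+1$. Write $X=(x,z,y)\in\mathbb R^{p+1}\times\mathbb R^{q+1}\times\mathbb R^k$ and
$$\mathbf C_{p,q}=\{q|x|^2=p|z|^2\},\qquad \mathbf C=\mathbf C_{p,q}\times\mathbb R^k,\qquad G=SO(p+1)\times SO(q+1).$$
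These cones carry multiplicity one. The group $G$ has the same orbits as $O(p+1)\times O(q+1)$. The *axis* is $\{x=0,\ z=0\}$. For a rigid motion $\Phi$, put $\|\Phi\|=|\Phi(0)|+|D\Phi-I|$.

For $k=0$, the smooth properly embedded $G$-invariant minimal hypersurfaces asymptotic to $\mathbf C$ are the dilates of two hypersurfaces $H_\pm$ [Ma, §4]. Each contains exactly one singular orbit, its *core*. Put $H_\lambda=|\lambda|H_{\operatorname{sign}\lambda}$ and $H_0=\mathbf C$. Outside a ball of radius $C|\lambda|$, $H_\lambda$ is the normal graph over $\mathbf C$ of a radial function $v_\lambda$.

We consider stationary integral $n$-varifolds $V$ in $B_1\subset\mathbb R^{n+1}$ satisfying:

**(M)** $\|V\|(B_1)\le\frac32\|\mathbf C\|(B_1)$ and $\|V\|(\overline B_{1/10})\ge\frac12\|\mathbf C\|(B_{1/10})$.

**(T)** $V$ has no *triple junction* in $B_{3/4}$. This means a point where some tangent cone consists of three half-hyperplanes meeting at $120^\circ$.

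Condition (T) holds for smooth hypersurfaces, boundaries, and cycles mod 2. If $p,q\ge2$, it follows from the other hypotheses of each theorem below (Lemma 2.2).

**Theorem 1.** *Let $k=0$ and $p,q\ge1$. There are $\delta_0,\alpha,C>0$, depending only on $p,q$, with the following property. Suppose that $|\lambda|\le\delta_0$, that $V$ satisfies (M) and (T), and that*
$$\int_{B_1}\operatorname{dist}(X,H_\lambda)^2\,d\|V\|\le E,\qquad 0<E\le\delta_0^2 .$$
*Then there are a rigid motion $\Phi$, a number $\lambda'$, and a function $u$ on $H_{\lambda'}\cap B_{3/5}$ such that $\operatorname{spt}V\cap B_{1/2}=\Phi(\operatorname{graph}u)\cap B_{1/2}$ and*
$$\|\Phi\|+\sup_{[1/4,1/2]}|v_{\lambda'}-v_\lambda|\le CE^{1/2},\qquad |\nabla^ju|\le CE^{1/2}|X|^{1+\alpha-j}\quad(j=0,1,2).$$
*In particular, in $B_{1/2}$ either $V$ is smooth, or it has one singular point, whose tangent cone is a rotation of $\mathbf C_{p,q}$.*

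**Theorem 2.** *Let $k=1$ and $p,q\ge1$. There is $\alpha=\alpha(p,q)>0$, and for each $\gamma>0$ there is $\delta_0>0$, such that the following holds whenever $V$ satisfies (M), (T) and $\int_{B_1}\operatorname{dist}(X,\mathbf C)^2\,d\|V\|\le\delta_0^2$.*

*(a) The set $\operatorname{sing}V\cap B_{1/2}$ lies in the graph over the axis of a function with $C^{1,\alpha}$ norm at most $\gamma$.*

*(b) Every singular point in $B_{1/2}$ has a unique tangent cone. Up to rotation, it is either $\mathbf C_{p,q}\times\mathbb R$ or a $G$-invariant cone with smooth link. In the second case the singular point is isolated.*

**Theorem 3.** *Let $V$ be a stationary integral $n$-varifold in $\mathbb R^{n+1}$ without triple junctions, having $\mathbf C$ as a blow-down. If $k\ge2$, assume also that every blow-down is a rotation of $\mathbf C$. Then a translate of $V$ is $G$-invariant and smooth off the axis.*

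### Previous results and what is new

**Isolated cones.** Edelen and Spolaor [ES, Theorem 3.1] proved Theorem 1 for area-minimizing $\mathbf C_{p,q}$, without needing (T). By [ES, Lemma 2.4], our bound on $v_{\lambda'}-v_\lambda$ is equivalent to their bound on $\lambda'$. Edelen [E] described degenerations near other cones in $\mathbb R^8$ under stability or index bounds. Simon and Solomon [SS], and Mazet [Ma] for all $p,q$, classified the smooth entire minimal hypersurfaces asymptotic to $\mathbf C_{p,q}$. Theorem 1 adds all the non-minimizing quadratic cones, including every quadratic cone in $\mathbb R^4,\dots,\mathbb R^7$.

**Cylinders.** For minimizing $\mathbf C_{p,q}$, uniqueness of the tangent cone $\mathbf C_{p,q}\times\mathbb R$ is due to Simon [S3], Székelyhidi [Sz1], and Firester, Tsiamis and Wang [FTW]. For the nearby singular set, the known results give rectifiability [NV], describe the points of top density [S2], or assume $G$-invariance [Sz2]. Halavati and Spolaor [HS] describe the local problem as largely open. They construct an entire minimal hypersurface asymptotic to $\mathbf C_{3,3}\times\mathbb R$ with a $\mathbf C_{4,3}$ singularity, so both cases of Theorem 2(b) occur.

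Theorem 2 controls all singular points near the cylinder, of every density, with no assumption of symmetry or stability. To my knowledge it is new even for area-minimizing hypersurfaces in $\mathbb R^9$. Earlier rigidity theorems for entire hypersurfaces asymptotic to $\mathbf C$ require more, such as one-sidedness [ESz] or a bound on the distance to $\mathbf C$ [FH]. For $k=1$, Theorem 3 needs only one blow-down.

I do not remove (T) when $\min(p,q)=1$, and I do not prove Theorem 2 for $k\ge2$.

**Method.** The maximal balls on the two sides of $\mathbf C$ are centred on $\{x=0\}$ and $\{z=0\}$. We measure how far the corresponding centres for $V$ are from two such subspaces, and show that this defect decays. The scheme of improving symmetry from scale to scale comes from Brendle and Choi [BC]. The two-point function in §3 is that of Andrews [An] and Brendle [B1], and Lemma 3.2 is an elliptic form of an inequality in [B2].

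## 2. Preliminaries

Write $M=\operatorname{spt}V$, and let $\Theta(X,r)$ be the density ratio. We use monotonicity, compactness and Allard's regularity theorem [Al] freely. Fix $\eta=\eta(n)>0$ such that singular points have density greater than $1+\eta$, and non-planar entire varifolds have density at infinity greater than $1+\eta$. We also use three known facts.

- A stationary cone contained in a half-space is supported in a hyperplane.
- If a tangent cone has multiplicity one and smooth link, then it is the unique tangent cone, and $V$ is smooth in a punctured neighbourhood of the point [S1].
- In cohomogeneity one, an invariant solution of the minimal surface or Jacobi equation that is smooth at a singular orbit is determined by its value there.

Call a stationary integral varifold in $U$, an open ball or $\mathbb R^{n+1}$, *admissible* if its density is less than 2 everywhere and it has no triple junctions.

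**Lemma 2.1.** *Let $V$ be admissible.*

*(a) We have $\dim\operatorname{sing}V\le n-2$. Moreover $U\setminus M$ is a disjoint union of open sets $\Omega_1,\Omega_2$, the sides, one on each side of every regular point.*

*(b) A limit of admissible varifolds with density less than 2 everywhere is admissible. Along a subsequence the sides converge.*

*(c) If an open ball disjoint from $M$ has $X\in M$ on its boundary, then $X$ is regular.*

*(d) An admissible cone with a flat open piece is a hyperplane.*

*Proof.* (a) A cone with density less than 2 and spine of dimension at least $n-1$ is a hyperplane or a triple junction. Dimension reduction gives the bound. Hence $U\setminus\operatorname{sing}V$ is simply connected, and transversal loops meet $\operatorname{reg}V$ an even number of times. This defines the sides.

(b) A small loop around the edge of a triple junction of the limit would meet the approximating varifolds three times. Convergence of the sides follows from Hausdorff convergence of supports and smooth convergence at regular points.

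(c) Any tangent cone at $X$ lies in a half-space, so it is a hyperplane of multiplicity one.

(d) By analyticity and (a), the cone contains a hyperplane. Subtracting it leaves a stationary integral cone of density less than 1, which is zero. ∎

Admissible varifolds will always come with labelled sides, and convergence includes convergence of the sides.

The density of $\mathbf C$ is $\Theta_{\mathbf C}=\ell_p\ell_q/\ell_{p+q}$, where $\ell_m=|S^m|(m/2\pi e)^{m/2}$. The sequence $\ell_m$ decreases to $\sqrt2$ [St], so $\Theta_{\mathbf C}\le\ell_1^2/\sqrt2<2$. Fix $\Theta_*\in(\Theta_{\mathbf C},2)$.

Suppose $V_i$ satisfy (M) and the integral hypothesis of Theorem 1 or 2, with $\delta_0\to0$. The constancy theorem gives $V_i\to\mathbf C$ in $B_1$. Hence
$$\Theta_{V_i}(X,r)\le\Theta_{\mathbf C}+o(1)\qquad(X\in B_{3/4},\ r\le1/5).\tag{2.1}$$

**Lemma 2.2.** *If $p,q\ge2$, then such $V_i$ satisfy (T) for large $i$.*

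*Proof.* Triple junctions have density $3/2$. Say $p\le q$. We have $\ell_3^2/\sqrt2<1.494$ and $\ell_2\ell_5/\sqrt2<1.497$. The densities for $(2,3)$ and $(2,4)$ are $1.487\ldots$ and $40/27$. So (2.1) settles every case except $(2,2)$, where $\Theta_{\mathbf C}=3/2$.

In that case, suppose $X_i$ is a triple junction. Then $X_i$ approaches the axis, and $\Theta(X_i,r)\to3/2$ uniformly for $r\le1/5$. Choosing intermediate scales by continuity, we obtain limit cones of density $3/2$ at any small prescribed positive distance from the set of triple junction cones. By parity, such a cone has a triple junction near each point of the edge in $B_1$. These points have the same density as the vertex, so they lie in the spine. The spine then has dimension $n-1$, and the cone is itself a triple junction cone, a contradiction. ∎

## 3. A maximum principle on the cut locus

Let $V$ be admissible in $U$. Let $\nu$ be the unit normal pointing out of $\Omega_1$, and put $A=D\nu$ and $L=\Delta+|A|^2$. At a regular point define
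$$\mu(X)=\sup_{X'\in M\setminus\{X\}}\frac{2\langle X-X',\nu(X)\rangle}{|X-X'|^2},\qquad R=\frac1\mu,\qquad c=X-R\nu .\tag{3.1}$$
By Taylor's formula, the limits of the quotient as $X'\to X$ are the normal curvatures. Thus $A\le\mu$ and $\mu\ge0$. Taylor's formula also shows that, on a compact smooth embedded piece, the quotient is uniformly Lipschitz with respect to $C^2$ perturbations of the embedding.

The *cut ball* $B_{R(X)}(c(X))$ is the largest ball tangent at $X$ on side 1 that misses $M$. At singular points put $R=0$ and $c=X$. Let
$$\Gamma=\{c(X):X\in M,\ R(X)<\infty\},\qquad d=\operatorname{dist}(\cdot,M).$$
Then $d(c(X))=R(X)$. Everything in this section applies equally to side 2.

**Lemma 3.1.** *The function $R:M\to[0,\infty]$ is continuous. Suppose $V_i\to V$ are admissible, their domains converge to $U$, and $M_i\ni X_i\to X\in M$. Then $R_i(X_i)\to R(X)$, provided $U=\mathbb R^{n+1}$ or the closed cut ball at $X$ lies in $U$.*

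*Proof.* At a regular point, use smooth convergence for $X'$ near $X$ and Hausdorff convergence elsewhere. The proviso ensures that points leaving $U$ do not affect the limit. At a singular point, $\limsup R_i(X_i)>0$ would give a ball contradicting Lemma 2.1(c). The same argument gives continuity. ∎

**Lemma 3.2.** *Let $X_0$ be regular, with $R(X_0)<\infty$ and closed cut ball in $U$. Let $\varphi\ge\mu$ be smooth near $X_0$, with equality at $X_0$. Then for every smooth $h>0$,*
$$L(\varphi h^2)\ge2\langle A\nabla h,\nabla h\rangle+2\varphi h\Delta h\quad\text{at }X_0 .$$

*Proof.* Put $B=\varphi I-A\ge0$. The assertion is the case $\zeta=\nabla h/h$ of
$$L\varphi+4\langle\nabla\varphi,\zeta\rangle+2\langle B\zeta,\zeta\rangle\ge0\qquad(\zeta\in T_{X_0}M).\tag{3.2}$$

First suppose $Be_1=0$ at $X_0$ for a unit vector $e_1$. Then $\nabla\varphi=\nabla A_{11}$ there. The geodesic in direction $e_1$ has second-order contact with the cut ball and does not enter it. So the third-order term vanishes, which gives $\nabla_1\varphi=\nabla_1A_{11}=0$.

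Extend $e_1$ and $\zeta$ by radial parallel transport. Let $t$ be the normal coordinate dual to $e_1$, and put $v=e_1-t\zeta$. The function $\langle Bv,v\rangle$ has a minimum at $X_0$. By the Codazzi equations and Simons' identity $\Delta A=-|A|^2A$, its Laplacian there is the left side of (3.2).

Otherwise the supremum (3.1) is attained at some $X_0'\ne X_0$, which is regular by Lemma 2.1(c). Write $X_0'-X_0=\rho l$ with $|l|=1$. The function
$$Z(X,X')=\tfrac12\varphi(X)|X'-X|^2+\langle X'-X,\nu(X)\rangle\ge0$$
vanishes at $(X_0,X_0')$. Differentiating in $X$ gives $\nabla\varphi=B\zeta_0$, where $\zeta_0=2l^\top/\rho$.

Both tangent planes are tangent to the cut ball. So an orthonormal basis $e_j$ at $X_0$ reflects to an orthonormal basis $e_j'=e_j-2\langle e_j,l\rangle l$ at $X_0'$. Sum the second derivatives of $Z$ along the pairs of geodesics with velocities $(e_j,e_j')$. Using minimality at both points,
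$$0\le\tfrac12\rho^2L\varphi-4\rho\langle\nabla\varphi,l\rangle+4\langle Bl^\top,l^\top\rangle=\tfrac12\rho^2\big(L\varphi-2\langle B\zeta_0,\zeta_0\rangle\big).$$
Hence the left side of (3.2) is at least $2\langle B(\zeta_0+\zeta),\zeta_0+\zeta\rangle\ge0$. ∎

**Proposition 3.3.** *Let $e,e'$ be orthonormal, $P\in\mathbb R^{n+1}$, and $0\le\delta<1/(6n)$. Put*
$$\Psi(c,\rho)=e\cdot c+(e'\cdot c)^2+\varepsilon\rho-\delta\big(|c-P|^2-\rho^2\big).$$
*Let $c_0\in\Gamma$ and $R_0=d(c_0)$. Suppose that $\overline B_{R_0}(c_0)\subset U$ and*
$$\varepsilon>8n\delta R_0,\qquad \varepsilon+2|e'\cdot c_0|+2\delta(|c_0-P|+R_0)\le\tfrac12.\tag{3.3}$$
*Then $c_0$ is not a local maximum of $\Psi(c,d(c))$ on $\Gamma$.*

*Proof.* Suppose it is, with value $\Psi_0$. Define
$$h(X)=\Psi(X,0)-(e'\cdot(X-c_0))^2-\Psi_0,\qquad g=Dh\cdot\nu-\varepsilon,\qquad f=g-\mu h .$$
Then $D^2h=-2\delta I$, and
$$\Psi(X-\rho\nu,\rho)-\Psi_0=h-\rho g+\big(e'\cdot(X-\rho\nu-c_0)\big)^2.\tag{3.4}$$
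So $f\ge0$ at regular points $X$ with $c(X)$ near $c_0$.

We have $\Delta h=-2n\delta$ and $\nabla g=A\nabla h$. Since $Dh\cdot\nu$ is a Jacobi field, $Lg=-\varepsilon|A|^2$. Take a point with $h>0$ and $f\ge0$ at which $\varphi$ touches $\mu$ from above. Lemma 3.2 gives
$$L\big(h(g-\varphi h)\big)\le-\varepsilon h|A|^2-2n\delta g+4n\delta\mu h\le h\big(2n\delta\mu-\varepsilon|A|^2\big).\tag{3.5}$$
Thus $L(hf)$ obeys the same bound in the viscosity sense.

Suppose first that $R_0>0$. We claim there is $X_0$ with $c(X_0)=c_0$ and $g(X_0)\ge0$. Let $c_j=c_0+e/j$. By (3.3), $\Psi(c_j,d(c_j))>\Psi_0$ for large $j$. Nearest points $X_j\in M$ to $c_j$ are regular and satisfy $R(X_j)\ge d(c_j)$. They subconverge to a point $X_0\in\partial B_{R_0}(c_0)$. We have $c(X_0)=c_0$, because either $X_0$ is the only contact point of this cut ball, or the ball has two contact points. If $g(X_0)<0$, then $\rho\mapsto\Psi(X_j-\rho\nu,\rho)$ is increasing near $R_0$. So the value at $c(X_j)$ exceeds $\Psi_0$, although $c(X_j)\to c_0$. This proves the claim. By (3.4), $h(X_0)=R_0g(X_0)$.

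*Case 1: $R_0>0$ and $g(X_0)>0$.* Define a smooth function $\rho(X)$ near $X_0$ by $\Psi(X-\rho\nu,\rho)=\Psi_0$ and $\rho(X_0)=R_0$. Since $\Psi$ decreases along the normal rays there, $\rho\le R$. So $\varphi=1/\rho$ touches $\mu$ from above.

Put $\tilde c=X-\rho\nu$ and $\psi=e'\cdot(\tilde c-c_0)$. By (3.4), $g-\varphi h=\varphi\psi^2$. At $X_0$, (3.5) becomes
$$2|\nabla\psi|^2+\varepsilon R_0|A|^2\le2n\delta .\tag{3.6}$$
With (3.3), this forces $R_0|A|<1/2$. Hence $D\tilde c(v)=(I-R_0A)v-(\partial_v\rho)\nu$ has length at least $\max(|v|/2,|\partial_v\rho|)$.

The image of $D\tilde c$ is therefore a hyperplane. It contains a vector $W=D\tilde c(v)\in\operatorname{span}(e,e')$ with $|v|=1$. Differentiating $\Psi(\tilde c,\rho)=\Psi_0$ and using (3.3) gives $|e\cdot W|\le|W|/2$. So $|\nabla\psi|^2\ge(e'\cdot W)^2\ge3/16$, contradicting (3.6).

*Case 2: $R_0>0$ and $g(X_0)=h(X_0)=0$.* Here $Dh\cdot\nu=\varepsilon<|Dh|$, so $\nabla h\ne0$. Since $\mu$ is continuous and $h(X_0)=0$, the function $f$ is differentiable at $X_0$, with gradient $(A-\mu)\nabla h$. This gradient vanishes because $f$ has a minimum there. Hence $|A|\ge\mu$ at $X_0$, and $\varepsilon|A|^2>2n\delta\mu$ nearby.

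By (3.5), $hf$ is nonnegative and strictly superharmonic on $\{h>0\}$ near $X_0$. But $hf=o(|X-X_0|)$, contradicting Hopf's lemma.

*Case 3: $R_0=0$.* Now $c_0$ is singular. Let $T$ be a tangent cone there, with link $\Sigma$, and put $\ell(X)=Dh(c_0)\cdot X$. This linear function is nonzero. By Lemma 3.1,
$$f_T:=D\ell\cdot\nu-\varepsilon-\mu_T\ell\ge0\quad\text{on }\operatorname{reg}T.$$
Since $\mu_T\to\infty$ at singular points, $T\cap\{\ell>0\}$ is smooth. It is nonempty because $T$ is not a hyperplane.

On this set $f_T$ is bounded and homogeneous of degree zero. Inequality (3.5), applied to $T$ with $\delta=0$, gives $\Delta(\ell f_T)\le-\varepsilon\ell|A|^2$. This holds in the viscosity sense, hence in distributions. Therefore
$$\operatorname{div}_\Sigma(\ell^2\nabla f_T)\le-\varepsilon\ell^2|A|^2\quad\text{on }\Sigma\cap\{\ell>0\}.$$
Test with $\chi(\ell/\tau)$, where $\chi\ge0$ vanishes on $(-\infty,1/2]$ and equals 1 on $[1,\infty)$. The function $\operatorname{div}_\Sigma(\ell^2\nabla\chi(\ell/\tau))$ is bounded independently of $\tau$ and supported in $\{0<\ell\le\tau\}$. The measure of this set tends to zero with $\tau$. So $A=0$ on $T\cap\{\ell>0\}$. By Lemma 2.1(d), $T$ is a hyperplane, a contradiction. ∎

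## 4. The symmetric models

Let $\Pi_1=\{x=0\}$, $\Pi_2=\{z=0\}$ and $F_0=(\Pi_1,\Pi_2)$. A *frame* is an image $F=(\Pi_1',\Pi_2')$ of $F_0$ under a rigid motion. Write $c_1,c_2$ for the maps (3.1) of the two sides. Define the *defect*
$$\mathcal D(V,F,B)=\sup_{X\in M\cap B}\ \max_{j=1,2}\ \operatorname{dist}(c_j(X),\Pi_j').$$
It is infinite if some cut radius is infinite. Singular points in $B$ lie within $2\mathcal D$ of the axis $\Pi_1'\cap\Pi_2'$.

Every Killing field $K$ satisfies $K(X)\cdot\nu(X)=K(c_j(X))\cdot\nu(X)$, since $DK$ is skew. Infinitesimal rotations of $x$ vanish on $\Pi_1$, and those of $z$ vanish on $\Pi_2$. So for $K$ in the Lie algebra of $G$,
$$|K\cdot\nu|\le2|DK|\,\mathcal D(V,F_0,B)\quad\text{on }\operatorname{reg}V\cap B.\tag{4.1}$$

A *model* is a nonzero entire admissible varifold with density at infinity less than 2 and $\mathcal D(V,F_0,\mathbb R^{n+1})=0$.

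**Lemma 4.1.** *Models are $G$-invariant and smooth off the axis. If $k=0$, every model is some $H_\lambda$. If $k=1$, a model cone is either $\mathbf C$ or has smooth connected link.*

*Proof.* The first assertion follows from the remarks above.

If $k=0$, the only $G$-invariant admissible cone is $\mathbf C$, since only one principal orbit in the sphere is minimal. So $V$ has blow-down $\mathbf C$. If $0\in M$, its tangent cone there is also $\mathbf C$, and monotonicity gives $V=\mathbf C$. Otherwise $V$ is smooth, hence some $H_\lambda$.

Let $k=1$ and let $T$ be a model cone. If the link avoids the poles $(0,0,\pm1)$, it is smooth. It is connected because the density is less than 2.

Suppose the link contains a pole. Every tangent cone of $T$ there is $G$-invariant and splits off the axis, so it equals $\mathbf C$. Write $|x|=\sin\rho\cos\theta$ and $|z|=\sin\rho\sin\theta$, where $\rho$ is the spherical distance to the pole. Put $W(\theta)=\cos^p\theta\sin^q\theta$, which is maximal exactly at the angle $\theta_0$ of $\mathbf C$. Near the pole, the profile of the link is an arc. In arclength it satisfies $\rho'\to1$ and $\theta\to\theta_0$ at the pole. It is critical for length weighted by $W\sin^{p+q}\rho$, and the Euler–Lagrange equation gives
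$$(W\rho')'=(p+q+1)\,W\cot\rho\,(1-\rho'^2)\ge0 .$$
Since $W\rho'$ starts at its largest possible value, $\theta\equiv\theta_0$ near the pole. By ODE uniqueness, $T$ contains $\mathbf C$. The remainder has density less than 1, so it vanishes. ∎

We next describe when the condition $c_1\in\Pi_1$ is stable under symmetric perturbations. Let $N$ be a smooth $O(p+1)$-invariant hypersurface. Then $\nu_x=ax$, where $a$ is a smooth principal curvature. Suppose $a>0$. Locally
$$N=\{|X|^2/2=w(\xi)\},\qquad\xi=(z,y),$$
with $w$ smooth. Where $x\ne0$, this is the implicit function theorem. Near $x=0$, write $N$ as a graph depending smoothly on $|x|^2$, and use $a\ne0$ to solve for $|x|^2$. If invariant hypersurfaces converge smoothly to $N$, their functions $w$ can be chosen to converge smoothly.

Regard $Dw$ as a vector in $\Pi_1$. Then $\nu=a(X-Dw)$. For tangent vectors $v$, and for points $X'$ in the same local piece,
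$$a|v|^2-\langle Av,v\rangle=a\,D^2w(d\xi(v),d\xi(v)),\tag{4.2}$$
$$|X'-Dw(\xi)|^2-a(X)^{-2}=2\big(w(\xi')-w(\xi)-Dw(\xi)\cdot(\xi'-\xi)\big).\tag{4.3}$$
On a model, $a=\mu>0$ and $c_1=Dw$.

Call a model cone $T$ *good* if it equals $\mathbf C$ or has smooth link, and satisfies the following two conditions.

**(G1)** At each regular point $X$, we have $D^2w>0$, and the closed cut ball meets $T$ only in the $O(p+1)$-orbit of $X$. The same holds on side 2, with $x$ and $z$ exchanged.

**(G2)** There are $\beta,C>0$ with this property. If $v$ is a Jacobi field on $\operatorname{reg}T\cap B_1$ with $|v|\le1$ and zero $G$-average, then some Killing field $K$ satisfies $\sup_{B_1}|K|\le C$ and $|v-K\cdot\nu|\le C|X|^{1+\beta}$ on $B_{1/2}$.

Below, *mode $(i,j)$* refers to spherical harmonics of degree $i$ in $x$ and degree $j$ in $z$. Zero average means that mode $(0,0)$ is absent.

**Lemma 4.2.** *The cone $\mathbf C$ is good for every $k$.*

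*Proof.* Take $\Omega_1=\{q|x|^2<p|z|^2\}$. Globally $2w=(1+p/q)|z|^2+|y|^2$, and similarly on side 2. By (4.3), $\mathbf C$ is a model satisfying (G1).

Put $m=p+q$ and $r=|(x,z)|$. A coefficient $f(r,y)$ of $v$ in mode $(i,j)$ satisfies
$$f_{rr}+\frac mrf_r+\Delta_yf=\frac{\lambda_{ij}}{r^2}f,\qquad \lambda_{ij}=m\Big(\frac{i(i+p-1)}p+\frac{j(j+q-1)}q-1\Big).$$

In modes $(1,0)$ and $(0,1)$ we have $\lambda_{ij}=0$. So $f$ is a bounded harmonic function in the unit ball of $\mathbb R^{m+1}\times\mathbb R^k$, radial in the first factor, with a removable singularity at $r=0$. Hence $f=f_0+f_1\cdot y+O(|X|^2)$.

In mode $(1,1)$ we have $\lambda_{11}=m$. So $f/r=O(1/r)$ is harmonic in the unit ball of $\mathbb R^{m+3}\times\mathbb R^k$, again with a removable singularity. Hence $f=f_2r+O(|X|^2)$. The terms $f_0$, $f_1\cdot y$ and $f_2r$ come from translations and rotations.

All remaining modes have $\lambda_{ij}\ge\lambda_*>m$. The $L^2$ norm of their sum over the link of $\mathbf C_{p,q}$ is a bounded subsolution of the equation with $\lambda_*$ in place of $\lambda_{ij}$. Choose $\beta\in(0,1)$ with $(1+\beta)(m+\beta)<\lambda_*$. For $|y_0|\le1/2$, compare this norm on $\{r<1/4,\ |y-y_0|<1/4\}$ with the supersolution
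$$C'r^{1+\beta}+C|y-y_0|^2+\tau r^{1-m},\qquad C'\gg C .$$
Letting $\tau\to0$ and setting $y=y_0$ bounds the norm by $C'r^{1+\beta}$. Interior estimates make the bound pointwise. ∎

**Lemma 4.3.** *Let $k=1$. A model cone with smooth link is good, unless it is a rotation of $\mathbf C_{p+1,q}$ or $\mathbf C_{p,q+1}$.*

*Proof.* Let $T$ be such a cone, other than these two. Put $s=|x|$ and $t=|z|$. Let $\gamma(\sigma)=(s,t,y)$ be the profile of its link $\Sigma$, in arclength. Its normal is $\nu=(as,bt,\nu_y)$. Here $a$ and $-b$ are the functions $\mu$ of the two sides, so $a>0>b$ and $b\le A\le a$. Writing $\nu'=\kappa\gamma'$, we have
$$\kappa=-pa-qb,\qquad sa'=(\kappa-a)s',\qquad tb'=(\kappa-b)t',\qquad\gamma''=-\gamma-\kappa\nu .\tag{4.4}$$
Where $s,t>0$, we have $\nu_s\ne0$, so $y/t$ is strictly monotone along $\gamma$. Thus $\gamma$ is an arc with endpoints on $\{st=0\}$, and $w$ is a single-valued 2-homogeneous function on a convex sector of the half-plane $\{(t,y):t\ge0\}$.

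*Proof of (G1).* Suppose the nonnegative function $a-\kappa=(p+1)a+qb$ vanishes at an interior point. Its derivative vanishes there too. Then (4.4) gives successively $a'=0$, $b'=0$ and $t'=0$. Hence $\nu=(as,bt,ay)$ at that point, and $\gamma\cdot\nu=0$ becomes $q(s^2+y^2)=(p+1)t^2$. So $\gamma$ is tangent to the profile of $\mathbf C_{p+1,q}$ and coincides with it. This was excluded.

At an endpoint $\sigma=0$ with $s=0$, the functions $a,b,t,y,\kappa$ are even in $\sigma$, and $\kappa=a$. Suppose $a-\kappa=o(\sigma^2)$. Then (4.4) gives $a''=0$, $b''=0$ and $t''=0$ at $\sigma=0$. The last equation says $ab=-1$, so $b^2=(p+1)/q$. Also $b^2t^2=y^2$ there. So this is an endpoint of the profile of $\mathbf C_{p+1,q}$, and again the profiles coincide. Therefore $\lim(a-\kappa)/\sigma^2>0$.

By (4.2), the images under $d\xi$ of the radial direction, the $z$-rotation directions and $\gamma'$ are $D^2w$-orthogonal. Their squares are $1$, $1-b/a$ and $1-\kappa/a$. At an endpoint with $s=0$, use the limit of $d\xi(\gamma')/\sigma$ as the last vector. At an endpoint with $t=0$, we have $\kappa=b$. Hence $D^2w>0$ everywhere, and $w$ is strictly convex on the sector.

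Two contact points of one cut ball have the same centre $Dw=(0,(1-b/a)z,w_y)$. So their $z$-components are positive multiples of each other, or both vanish. Strict convexity then shows that they have the same $\xi$, hence the same $|x|$. Side 2 is symmetric. This proves (G1).

*Proof of (G2).* We determine the eigenvalues at most $n-1$ of $-(\Delta_\Sigma+|A|^2)$ outside mode $(0,0)$. Each mode is a Sturm–Liouville problem on $\gamma$. Its potential contains the term $i(i+p-1)/s^2+j(j+q-1)/t^2$, which increases strictly with $i$ and $j$.

- *Mode $(1,1)$.* The rotation field $(a-b)x_1z_1$ has eigenvalue $n-1$ and a positive coefficient, so it is the ground state. All other modes with $i,j\ge1$ lie strictly above $n-1$.

- *Mode $(1,0)$.* The translation field $ax_1$ is the ground state, with eigenvalue 0. The rotation field $y\nu_{x_1}-x_1\nu_y=ax_1w_y$ has eigenvalue $n-1$. By strict convexity, $w_y$ has at most one interior zero on $\gamma$. By orthogonality it has one. Sturm's oscillation theorem shows that this field is the second eigenfunction.

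- *Mode $(2,0)$.* We compute
$$L(ax_1x_2)=L(x_2\nu_{x_1})=2\langle A\nabla x_1,\nabla x_2\rangle=\frac{2x_1x_2}{s^2}\big(\langle A\nabla s,\nabla s\rangle-a\big).$$
The last factor is negative, since $A\le a$ and $|\nabla s|^2=1-a^2s^2$. Integrate over $\Sigma$ against the ground state having the sign of $x_1x_2$. This shows that its eigenvalue exceeds $n-1$. The same follows for all modes $(i,0)$ with $i\ge2$.

The modes $(0,j)$ are symmetric. Now expand a bounded Jacobi field with zero average in homogeneous Jacobi fields. The terms of degree at most 1 come from Killing fields. The other degrees are bounded away from 1, since the spectrum is discrete. Orthogonality and interior estimates give (G2). ∎

## 5. Decay of the defect

Suppose admissible varifolds $V_i$ converge to a good cone $T$. Over compact subsets of $\operatorname{reg}T$, $M_i$ is the graph of a function $u_i\to0$. Let $\bar u_i$ be its $G$-average. We argue on side 1 throughout.

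**Lemma 5.1.** *Let $M_i\ni X_i\to X\in\operatorname{reg}T$. Put $\rho=\operatorname{dist}(X,\operatorname{sing}T)$ and $N=G\cdot(T\cap\overline B_{\rho/2}(X))$. Suppose $N$ and the closed cut ball at $X$ lie in the limit domain. Then for large $i$,*
$$\operatorname{dist}(c(X_i),\Pi_1)\le C(T)\sum_{j=0}^2\rho^j\sup_N|\nabla^j(u_i-\bar u_i)| .$$

*Proof.* Scale so that $\rho=1$. Up to translations preserving $T$, the point $X$ then ranges over a compact set, so the constants below are uniform.

By (G1), for large $i$ the supremum defining $\mu(X_i)$ may be restricted to the graph over $N$. Let $\bar M_i$ be the graph of $\bar u_i$ over $N$, and let $\bar X_i\in\bar M_i$ correspond to $X_i$.

The hypersurface $\bar M_i$ is invariant. Consider its tangent ball at $\bar X_i$ of radius $1/a(\bar X_i)$, whose centre lies in $\Pi_1$. This ball misses $\bar M_i$. Near the $O(p+1)$-orbit of $X$, this follows from (4.3) and $D^2w>0$. Away from the orbit, it follows from (G1). Since $a$ is a principal curvature, this ball is the cut ball of $\bar M_i$.

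Finally, the quotient in (3.1) is Lipschitz in $C^2$. So the two centres differ by at most $C\|u_i-\bar u_i\|_{C^2(N)}$. ∎

**Lemma 5.2.** *Suppose also that the domains exhaust $\mathbb R^{n+1}$ and $\mathcal D(V_i,F_0,B_1)\le\omega_i$, where $0<\omega_i\to0$. Along a subsequence there are rigid motions $\Phi_i$ with $\|\Phi_i\|\le C\omega_i$ such that*
$$\limsup_i\ \omega_i^{-1}\mathcal D(V_i,\Phi_iF_0,B_\theta)\le C\theta^{1+\beta}\qquad(0<\theta\le1/20).$$
*Here $C$ and $\beta$ depend only on $T$.*

*Proof.* Integrate (4.1) along orbits. On each compact subset of $\operatorname{reg}T\cap B_1$, we get $|u_i-u_i\circ g|\le C(p,q)\omega_i$ for all $g\in G$ and large $i$. These are differences of solutions of the minimal surface equation. So $(u_i-\bar u_i)/\omega_i$ subconverges smoothly to a Jacobi field $v$ with $|v|\le C$ and zero average.

Take $K$ from (G2), put $\Phi_i=\exp(\omega_iK)$, and replace $V_i$ by $\Phi_i^{-1}V_i$. The new limit is $v-K\cdot\nu$ minus its average, so it is bounded by $C|X|^{1+\beta}$. The cut radii are bounded on $B_1$ by Lemma 3.1, so we still have
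$$\mathcal D(V_i,F_0,B_{1/2})\le C_1\omega_i .$$
If $X_i\to X\in\operatorname{reg}T\cap B_{1/4}$, Lemma 5.1 and interior estimates give
$$\limsup_i\ \omega_i^{-1}\operatorname{dist}(c(X_i),\Pi_1)\le C|X|^{1+\beta}.\tag{5.1}$$

It remains to treat sequences $X_i\to X\in\operatorname{sing}T\cap\overline B_\theta$. Then $P_i=c(X_i)\to X$. Fix $0<\tau\ll\theta$ and consider the compact set
$$D_i=\{c\in\Gamma_i:\ \operatorname{dist}(c,\operatorname{sing}T)\le\tau,\ |c-P_i|\le\theta\}.$$
For large $i$, we have $d\le2\tau$ on $D_i$. So its points come from points of $M_i\cap B_{3\theta}$, and they lie within $C_1\omega_i$ of $\Pi_1$.

Choose orthonormal $e,e'\in\Pi_1^\perp$ with $e\cdot P_i=\operatorname{dist}(P_i,\Pi_1)$. This is possible because $p\ge1$. Apply Proposition 3.3 with
$$P=P_i,\qquad\delta=C_1\omega_i/\theta^2,\qquad\varepsilon=17n\delta\tau .$$
Conditions (3.3) hold on $D_i$ for large $i$. So the maximum of $\Psi$ over $D_i$ is attained at a point $Q_i$ with $|Q_i-P_i|=\theta$ or $\operatorname{dist}(Q_i,\operatorname{sing}T)=\tau$. Comparing with the value at $P_i$ gives
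$$\operatorname{dist}(P_i,\Pi_1)\le\big(e\cdot Q_i-\delta|Q_i-P_i|^2\big)+C_1^2\omega_i^2+C\omega_i\tau^2/\theta^2 .$$
In the first case the bracket is nonpositive. In the second case, the points of $M_i$ giving $Q_i$ subconverge to a regular point of $T\cap\overline B_{3\theta}$, by Lemma 3.1. Then (5.1) bounds the bracket by $C\theta^{1+\beta}\omega_i$ for large $i$. Divide by $\omega_i$, let $i\to\infty$, and then let $\tau\to0$. ∎

Let $\mathcal V(\Lambda)$ be the class of admissible varifolds in $B_\Lambda$ with $\Theta(0,\Lambda)\le\Theta_*$. We allow $\Lambda=\infty$. There is $C_0$ such that, on both sides,
$$V\in\mathcal V(\Lambda),\quad\Lambda\ge C_0,\quad\Theta(0,1)\ge1+\eta\quad\Longrightarrow\quad R\le C_0\ \text{ on }M\cap B_1.\tag{5.2}$$
Otherwise some limit would lie in a half-space and have density at infinity in $(1,2)$. This is impossible, because its blow-down is supported in a hyperplane.

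For $k=1$, call a radius $r$ *exceptional* if a rotation of $(2r)^{-1}V$ satisfies the hypotheses of Theorem 1 with $\lambda=0$, for $\mathbf C_{p+1,q}$ or $\mathbf C_{p,q+1}$. For $k=0$, no radius is exceptional. The proof of Theorem 1 uses only $k=0$, so this is not circular.

**Lemma 5.3.** *Let $k\le1$. There is $\varepsilon_1\in(0,1/4)$ with the following property. Suppose $V\in\mathcal V(\Lambda)$ with $\Lambda\ge1/\varepsilon_1$, the radius 1 is not exceptional, and*
$$\Theta(0,1)\ge1+\eta,\qquad\Theta(0,1/\varepsilon_1)-\Theta(0,\varepsilon_1)\le\varepsilon_1,\qquad\omega:=\mathcal D(V,F,B_1)\le\varepsilon_1 .$$
*Then there are $\theta\in[\varepsilon_1,1/2]$ and $\Phi$ with $\|\Phi\|\le\omega/\varepsilon_1$ and $\mathcal D(V,\Phi F,B_\theta)\le\theta\omega/2$.*

*Proof.* The case $\omega=0$ is trivial. Take counterexamples $(V_i,F_i)$ with $\varepsilon_1=1/i$. They subconverge to an admissible cone $T$ that is singular at 0. By Lemma 3.1, the axis of $F_i$ passes within $o(1)$ of the origin. After rigid motions moving the origin by $o(1)$, we may assume $F_i=F_0$.

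By (5.2) and Lemma 3.1, $T$ is a model cone. Since the radius 1 is not exceptional, Lemmas 4.1–4.3 show that $T$ is good. Apply Lemma 5.2 to the dilates $2V_i$, and choose $\theta$ small depending on $T$. This contradicts the choice of $V_i$ for large $i$. ∎

**Proposition 5.4.** *Let $k\le1$. There are $\varepsilon_2,C>0$ and $\alpha\in(0,1)$ with the following property. Suppose $V\in\mathcal V(\Lambda)$, $\Lambda\ge1/\varepsilon_2$, and $\omega:=\mathcal D(V,F,B_1)\le\varepsilon_2$. Then there are $\Phi$ with $\|\Phi\|\le C\omega$ and $r_*\in[0,1]$ such that*
$$\mathcal D(V,\Phi F,B_r)\le C\omega r^{1+\alpha}\qquad(r_*<r\le1).$$
*Moreover, either $r_*=0$, or $\Theta(0,r_*)<1+\eta$, or $r_*$ is exceptional.*

*Proof.* We construct radii $r_j$ and frames $F^j$, starting with $r_0=1$ and $F^0=F$. Put $\omega_j=r_j^{-1}\mathcal D(V,F^j,B_{r_j})$. Stop if $\Theta(0,r_j)<1+\eta$ or $r_j$ is exceptional. Otherwise proceed as follows.

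- If $\Theta(0,r_j/\varepsilon_1)-\Theta(0,\varepsilon_1r_j)>\varepsilon_1$, keep the frame and halve the radius. Then $\omega_{j+1}\le2\omega_j$.
- If not, apply Lemma 5.3 at scale $r_j$. Then $\omega_{j+1}\le\omega_j/2$.

The radii at least halve at each step. By monotonicity, the first case therefore occurs at most $N=N(\varepsilon_1)$ times. Hence $\omega_j\le4^N2^{-j}\omega$, and the construction can continue if $4^N\varepsilon_2\le\varepsilon_1$.

Since $r_j\ge\varepsilon_1^j$, we have $2^{-j}\le r_j^\alpha$ with $\alpha=\log2/\log(1/\varepsilon_1)$. The motion used at step $j$ has translation part at most $C\omega_jr_j$ and rotation part within $C\omega_j$ of $I$. So there is a final or limiting frame $\Phi F$. On $B_{(C_0+1)r_j}$ it differs from $F^j$ by at most $C2^{-j}\omega r_j$.

With (5.2), this proves the estimate at each $r_j$ before stopping. The estimate at intermediate radii follows. Let $r_*$ be the stopping radius, or 0 if the construction never stops. ∎

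## 6. Proof of Theorem 1

Take $\alpha$ from Proposition 5.4. Consider any sequence $V_i,\lambda_i,E_i$ satisfying the hypotheses with $\delta_0\to0$. It suffices to prove the conclusion along a subsequence, with some $C$ independent of $i$. Put $\omega_i=E_i^{1/2}$.

We have $V_i\to\mathbf C$, and we label the sides accordingly. By elliptic estimates, on compact subsets of $\mathbf C\cap B_1\setminus\{0\}$,
$$M_i\text{ is the graph of }v_{\lambda_i}+O(\omega_i)\text{ in every }C^j\text{ norm}.\tag{6.1}$$

If $V_i$ has a singular point in $\overline B_{1/2}$, call it $X_i$ and put $\rho_i=0$. Otherwise let $X_i$ maximize $|A|$ on $M_i\cap\overline B_{1/2}$, and put $\rho_i=|A(X_i)|^{-1}$. Pass to a subsequence on which the same case always occurs. In both cases $X_i\to0$ and $\rho_i\to0$. We compute cut balls in the domain $B_{1/2}(X_i)$, where $V_i$ is admissible by (2.1) and (T).

**Step 1: the initial defect.** Fix a small $r_1>0$. By (6.1) and Lemmas 3.1 and 5.1, points of $\Gamma_i\cap\partial B_{r_1}$ lie within $C\omega_i$ of $\Pi_1$. Apply Proposition 3.3 on $\Gamma_i\cap\overline B_{r_1}$ with $e,e'\in\Pi_1^\perp$ and $\delta=0$, and let $\varepsilon\to0$. This gives the same bound on $\Gamma_i\cap B_{r_1}$. Side 2 is identical. So for a fixed $r_0\ll\min(r_1,\varepsilon_2)$,
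$$\mathcal D(V_i,F_0,B_{r_0}(X_i))\le C\omega_i .$$

**Step 2: choice of the model.** In the smooth case, $\rho_i^{-1}(V_i-X_i)$ subconverges smoothly to a non-planar entire hypersurface. So in both cases there is a fixed $\Lambda_1$ such that $\Theta(X_i,r)\ge1+\eta$ for $r>\Lambda_1\rho_i$.

Apply Proposition 5.4 at $X_i$ and scale $r_0$. After moving $V_i$ by a rigid motion of size $O(\omega_i)$, which preserves (6.1), we have
$$\mathcal D(V_i,F_0,B_r(X_i))\le C\omega_ir^{1+\alpha}\qquad(\Lambda_1\rho_i<r\le r_0).\tag{6.2}$$
Together with (5.2), this gives $|X_i|\le C\rho_i$.

Let $0<s_i\to0$ with $s_i\ge\rho_i$. By (6.2), every limit of $s_i^{-1}V_i$ is a model, hence some $H_\lambda$. If $\rho_i/s_i\to0$, the limit contains the origin, so it is $\mathbf C$. If $s_i=\rho_i>0$, the limit is a smooth $H_{\lambda_\infty}$.

In the singular case put $\lambda_i'=0$. In the smooth case choose $\lambda_i'$ with $\lambda_i'/\rho_i\to\lambda_\infty$ such that the core of $H_{\lambda_i'}$ meets $M_i$. This is possible because rays from the origin cross $H_{\lambda_\infty}$ transversally at its core.

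We have identified the limits at all scales. By Allard's theorem, $M_i$ agrees in $B_{3/4}$ with the normal graph over $H_{\lambda_i'}$ of a function $u_i$ satisfying
$$\sup\ \sum_{j\le3}|X|^{j-1}|\nabla^ju_i|\to0 .$$
In the smooth case, $u_i$ vanishes at a point of the core.

**Step 3: the estimate.** By (4.1), (6.1) and (6.2),
$$|u_i-u_i\circ g|\le C\omega_i|X|^{1+\alpha}\qquad(g\in G).\tag{6.3}$$
Away from the origin, $v_{\lambda_i}-v_{\lambda_i'}$ solves a linear ODE with bounded coefficients. With (6.1), this gives
$$\sup_{1/4\le|X|\le3/4}|u_i|\le C\Big(\omega_i+\sup_{1/4\le|X|\le1/2}|u_i|\Big).\tag{6.4}$$

We claim that $|u_i|\le C\omega_i|X|^{1+\alpha}$ for $|X|\le1/2$. If not, along a subsequence there are $\tau_i>0$ such that
$$N_i=\max_{|X|\le1/2}\frac{|u_i|}{|X|^{1+\alpha}+\tau_i}\quad\text{satisfies}\quad N_i/\omega_i\to\infty .$$
Let the maximum be attained at radius $s_i>0$, and put
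$$\hat u_i(X)=\frac{u_i(s_iX)}{N_i(s_i^{1+\alpha}+\tau_i)} .$$
By (6.4), $|\hat u_i|\le C\max(1,|X|^{1+\alpha})$ for $|X|\le3/(4s_i)$. Also $|\hat u_i|=1$ somewhere on the unit sphere, and $\lambda_i'/s_i$ is bounded. So $\hat u_i$ subconverges to a nonzero bounded Jacobi field on $H_{\hat\lambda}\cap B_{3/2}$, for some $\hat\lambda$. By (6.3) this field is $G$-invariant.

If $\hat\lambda\ne0$, the field vanishes on the core, hence identically. If $\hat\lambda=0$, it is a combination of the powers $r^\gamma$ with $\gamma^2+(p+q-1)\gamma+(p+q)=0$. Both roots have negative real part, so a bounded combination is zero. In either case we have a contradiction, and the claim follows.

By (6.4), the claim extends to $|X|\le3/4$. Scaled Schauder estimates give the bounds on $\nabla u_i$ and $\nabla^2u_i$. Comparison with (6.1) gives $|v_{\lambda_i'}-v_{\lambda_i}|\le C\omega_i$ on $[1/4,1/2]$. ∎

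## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Fix $r_0$ small depending only on $p,q$. Let $X\in\operatorname{sing}V\cap\overline B_{1/2}$, and work in the domain $B_{1/5}(X)$. As $\delta_0\to0$, such points approach the axis. By Lemma 3.1,
$$\mathcal D(V,F_0,B_{r_0}(X))\le\omega r_0,$$
where $\omega\to0$ as $\delta_0\to0$, uniformly in $X$.

By (2.1), Proposition 5.4 applies at $X$ and scale $r_0$. It gives a frame $F_X$ and a radius $r_X\le r_0$ such that
$$\mathcal D(V,F_X,B_r(X))\le C\omega r^{1+\alpha}\qquad(r_X<r\le r_0).\tag{7.1}$$
The unit direction $e_X$ of the axis of $F_X$ is within $C\omega$ of the $y$-direction.

Since $X$ is singular, $\Theta(X,r)>1+\eta$ for all $r$. So either $r_X=0$ or $r_X$ is exceptional. In the second case, Theorem 1 shows that $X$ is the only singular point in $B_{r_X}(X)$. It also shows that the tangent cone at $X$ is unique and is a rotation of $\mathbf C_{p+1,q}$ or $\mathbf C_{p,q+1}$.

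(a) Let $X'\ne X$ be another singular point in $\overline B_{1/2}$. Then $|X'-X|\ge r_X$. If $|X'-X|\le r_0/2$, apply (7.1) with $r=2|X'-X|$. Both points lie within $C\omega r^{1+\alpha}$ of the axis of $F_X$, so
$$\operatorname{dist}(X'-X,\mathbb Re_X)\le C\omega|X'-X|^{1+\alpha}.$$
This also holds if $|X'-X|>r_0/2$, because both points lie within $C\omega$ of the $y$-axis. Exchanging $X$ and $X'$ gives $|e_X-e_{X'}|\le C\omega|X-X'|^\alpha$.

Thus the singular set in $\overline B_{1/2}$ is a graph over a compact subset of the axis. With the slopes $e_X$, it satisfies Whitney's $C^{1,\alpha}$ compatibility conditions with constant $C\omega$. Whitney's extension theorem gives (a).

(b) Only the case $r_X=0$ remains. By (7.1), the axis of $F_X$ passes through $X$, and every tangent cone at $X$ is a model cone in this one frame. If some tangent cone has smooth link, then by [S1] it is unique and $X$ is isolated. It is $G$-invariant in the frame $F_X$ by Lemma 4.1. Otherwise, by the same lemma, every tangent cone is the copy of $\mathbf C$ determined by $F_X$. ∎

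**Proof of Theorem 3.** The varifold $V$ lies in $\mathcal V(\infty)$. Choose $s_i\to\infty$ with $s_i^{-1}V\to\mathbf C$. Along a subsequence, and with suitably labelled sides, Lemma 3.1 gives
$$\omega_i=\mathcal D(s_i^{-1}V,F_0,B_1)\to0 .$$

Suppose the iteration in Proposition 5.4, started at radius $s_i$, continues down to a radius $\bar r$ independent of $i$. It then gives frames $F_i$, with rotation parts tending to $I$, such that
$$\mathcal D(V,F_i,B_r)\le C\omega_i\,r\,(r/s_i)^\alpha\to0\quad\text{for each fixed }r>\bar r .$$
The subspaces of $F_i$ stay at bounded distance from the origin. So the frames subconverge to a translate of $F_0$, in which the defect vanishes. Lemma 4.1 then gives the theorem.

It remains to justify the supposition. We have $\Theta(0,r)\ge1+\eta$ for large $r$. This settles $k=0$, and shows in that case that $V$ is a translate of some $H_\lambda$.

Let $k=1$, and suppose there are arbitrarily large exceptional radii. Then some rotated blow-down satisfies the hypotheses of Theorem 1 for $\mathbf C_{p+1,q}$ or $\mathbf C_{p,q+1}$. Being a singular cone, it is a rotation of that cone. By the case $k=0$, applied to that cone, all blow-downs of $V$ have an isolated singularity. This contradicts the hypothesis.

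Let $k\ge2$. The proof of Lemma 5.3 applies to $r^{-1}V$ for all large $r$. Indeed, the limit cone in that proof is now a blow-down of $V$, so it is a rotation of $\mathbf C$ with zero defect in $F_0$. The centres of its cut balls on the two sides span subspaces of dimensions $q+1+k$ and $p+1+k$, in some order. These must be $\Pi_1$ and $\Pi_2$. Hence the limit is $\mathbf C$, which is good by Lemma 4.2, and the iteration proceeds as before. ∎
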